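# Complexity and Surface Area: Explicit Spherical Cubes in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A tiling of $\mathbb R^n$ by the integer translates of one tile is judged by two numbers: the surface area of the tile, and the time it takes to find the translate that contains a given point. The cube has area $2n$ and takes linear time. The spherical cube of Kindler, O'Donnell, Rao, and Wigderson has area $4\pi\sqrt n$, which is the optimal order, but it is random and takes exponential time.

I construct a deterministic tile with area $(2\sqrt2\pi+o(1))\sqrt n$ in which every point is located in $n^{1+o(1)}$ operations. I also construct a randomized rounding from $\mathbb R^n$ to $\mathbb Z^n$, just as fast, that separates any $x$ and $y$ with probability at most $(\sqrt2\pi+o(1))\|x-y\|_2$. This settles the open problem of efficient isoperimetric tilings. It also gives efficient replicable mean estimation with the sample size previously reached only in exponential time.

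## 1. Introduction

Eighteen years ago, Kindler, O'Donnell, Rao, and Wigderson [KORW08] found a body that tiles $\mathbb R^n$ by $\mathbb Z^n$ and has surface area at most $4\pi\sqrt n$. No tile beats the ball of volume one, whose area is about $\sqrt{2\pi en}$. Their work answered a question of [FKO07] and built on [Hol07, Raz08]. It came with a randomized rounding that moves every coordinate by at most $1$ and separates $x$ from $y$ with probability at most $2\pi\|x-y\|_2$. Another proof followed in [AK09], and a convex tile with area $n^{1/2+o(1)}$ in [NR23].

Two things were left wanting. The first is speed. The rounding draws random droplets until one covers $x$, and that takes $2^{\Omega(n)}$ draws. The second is explicitness, since the tile comes out of a random process.

Speed has since become a question in statistics. Hopkins, Impagliazzo, Kane, Liu, and Ye [HIKLY24] showed that sample-optimal replicable mean estimation is computationally equivalent to (approximately) tiling space with nearly minimal surface area. They left open whether such a tiling can be efficient, even with periodicity dropped. To my knowledge, the efficient tilings found so far, such as those from the lattices of [Mic04], save only a polylogarithmic factor over the cube.

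This paper supplies both speed and explicitness. It also lowers the constants of [KORW08] by a factor of $\sqrt2$. Write $|\cdot|$ for the Euclidean norm.

**Theorem 1** (Fast rounding). *There is a random map $R\colon\mathbb R^n\to\mathbb Z^n$, determined by $n^{o(1)}$ independent uniform numbers in $[0,1)$, with the following properties.*

- *Always, $\|R(x)-x\|_\infty<1$ and $R(x+k)=R(x)+k$ for $k\in\mathbb Z^n$.*
- *Always, $R(x)$ is computed in $n^{1+o(1)}$ operations.*
- *For all $x,y$, we have $P\{R(x)\ne R(y)\}\le(\sqrt2\pi+o(1))\,|x-y|$. The $o(1)$ depends only on $n$.*

**Theorem 2** (Explicit spherical cube). *There is an explicit set $\Omega\subseteq(-1,1)^d$ whose integer translates partition $\mathbb R^d$ and whose surface area is at most $(2\sqrt2\pi+o(1))\sqrt d$. A deterministic algorithm finds the translate containing any given point in $d^{1+o(1)}$ operations.*

The plan has a parallel in coding theory. Random codes are optimal and take exponential time, as random droplets do. Wang's dissertation [Wan21] confines random coding to small kernels placed at the nodes of a tree. Each level multiplies a potential function by an eigenvalue, and the loss per level becomes negligible as the kernel grows. Pruning then cuts the complexity.

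I also place random kernels on a tree, but with different objects. A node holds a weighted list of droplet centers instead of a synthetic channel. The random kernel merges two lists and prunes the result. The potential is the Fisher information of the weights. A kernel that keeps $L$ centers turns out to have eigenvalue $1+O(1/\log^2L)$, so $L=n^{o(1)}$ makes the loss over all levels $1+o(1)$. No theorem of [Wan21] is needed.

Several smaller parts are borrowed. The cosine-squared droplet is from [KORW08]. Merging weighted lists along a tree is how divide-and-conquer sequential Monte Carlo works [L+17]. Sparsifying by heavy-tailed multipliers resembles precision sampling [AKO11]. The cost $1/T^2$ of a smooth window of width $T$ is familiar from IMS localization in spectral theory. The final choice uses the known race of exponential clocks [MJ18, AS19], which is responsible for the factor $\sqrt2$.

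### 1.1. Organization

Section 2 defines the kernel and the tree. Section 3 computes the eigenvalue and shows that pruning rarely fails. Section 4 proves Theorem 1. Section 5 removes the randomness and proves Theorem 2. Section 6 draws consequences and compares with past work.

## 2. Random Kernels on a Tree

### 2.1. Problem Setup and Primary Definitions

Surface area means perimeter in the sense of De Giorgi, which is the usual area for piecewise smooth bodies. A tile need not be convex or connected. An *operation* is an arithmetic operation, comparison, integer part, square root, logarithm, or sine on real numbers, or an operation in a field of size $n^{O(1)}$. Section 5.3 comments on finite precision.

Throughout, $\log$ has base $2$ and $\operatorname{clip}(t):=\min(1,\max(0,t))$. I assume that $n$ is large. For bounded $n$, the shifted cube $\lfloor x+\xi\mathbf 1\rfloor$ with uniform $\xi\in[0,1)$ serves as $R$. Put
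$$T:=\lceil(\log n)^{2/3}\rceil,\qquad \eta:=T^{-2},\qquad q:=2^{T+1},\qquad L:=4^{T+3},\qquad H:=\lceil\log n\rceil.$$
Thus $L=n^{o(1)}$ and $H/T^2\to0$, while $2^T$ outgrows every power of $\log n$.

Let $B$ be the least number of the form $2\cdot3^j$ with $B\ge20\log n$. Let $\mathbb F:=\mathbb F_2[X]/(X^B+X^{B/2}+1)$. This is a field, and I identify its elements with $B$-bit strings.

### 2.2. Why Soft Kernels

This subsection is motivation only. Suppose that we round two halves of the coordinates separately. The output changes when either half changes, so the two separation probabilities add. Repeating this down to single coordinates gives $\|x-y\|_1$, the bound for the cube.

Now let each half keep a probability distribution over centers, stored as its entrywise square root, a unit vector. For moving unit vectors $a'$ and $a''$,
$$\Bigl|\frac{d}{dt}(a'\otimes a'')\Bigr|^2=|\dot a'|^2+|\dot a''|^2. \tag{1}$$
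Here squares add, which leads to $\|x-y\|_2$. The price is that the support sizes multiply. So the kernel has to shorten the list continuously, and almost without increasing the squared speed. That squared speed is a quarter of the Fisher information.

### 2.3. Two Windows

For $r>0$ let $\gamma(r):=\pi(-T-2\log r)/T$. For $r\ge0$ define
$$f(r):=\begin{cases}r\sqrt{2/T}\,\sin\gamma(r)&\text{if }2^{-T}<r<2^{-T/2},\\0&\text{otherwise,}\end{cases}\qquad \chi(r):=\operatorname{clip}(2^{T+1}r-1).$$
The function $f$ will prune, and $\chi$ will count the survivors. Both are nonnegative, Lipschitz, and smooth except at two corners, where I set the derivative to $0$. Note that $f^2\le(2/T)2^{-T}$, and that $f(r)\ne0$ implies $\chi(r)=1$.

**Lemma 3** (Window sums). *Let $a>0$ and $r_k:=2^{k/2}a$. Then*
$$\sum_{k\in\mathbb Z}2^{-k}f(r_k)^2=a^2,\qquad \sum_{k\in\mathbb Z}f'(r_k)^2\le1+\frac{83}{T^2},\qquad \sum_{k\in\mathbb Z}\chi'(r_k)^2\le\frac L8.$$

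*Proof.* The angles $\gamma(r_k)$ are spaced $\pi/T$ apart, so exactly $T$ of them lie in $[0,\pi)$. Over these, $\sum e^{2i\gamma}=0$. Hence
$$\sum\sin^2\gamma=\sum\cos^2\gamma=T/2,\qquad\sum\sin\gamma\cos\gamma=0.$$
The first claim follows. Inside the window,
$$f'=\sqrt{2/T}\,\Bigl(\sin\gamma-\frac{2\pi}{T\ln2}\cos\gamma\Bigr).$$
Since $(2\pi/\ln2)^2<83$, the second claim follows; omitting a corner $\gamma=0$ only lowers the sum. Lastly, at most two of the $r_k$ lie in $(2^{-T-1},2^{-T})$, and each contributes $4^{T+1}$ to the third sum. ∎

### 2.4. List Transformation and Tree

Fix a binary tree of height $H$ whose leaves are the $n$ coordinates and whose internal nodes have two children each. Let $S_v$ be the set of coordinates below node $v$. A *center* at $v$ is a point $z\in(q^{-1}\mathbb Z)^{S_v}$.

For each height $h=1,\dots,H$, draw a uniform $\alpha_h\in\mathbb F$ and a uniform polynomial $Q_h$ over $\mathbb F$ of degree less than $L^2$, all independently. These $H(L^2+1)B$ bits are the *discrete seed*.

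Let $z$ be a center at a node $v$ of height $h\ge1$. Read the binary expansion of $qz_i\bmod q$ as an element $c_i\in\mathbb F$. The *fingerprint* of $z$ is $\varphi(z):=\sum_{i\in S_v}c_i\alpha_h^i$. The *multiplier* of $z$ is $M(z):=2^{k/2}$ if the first $1$ of the string $Q_h(\varphi(z))$ is at position $k$. If the string is zero, $M(z):=0$. Thus
$$P\{M(z)=2^{k/2}\}=2^{-k}\qquad(1\le k\le B). \tag{2}$$

Given $x\in\mathbb R^n$, each node $v$ receives a nonnegative vector $a_v$ indexed by its centers. At leaf $i$, let
$$a_i(z):=\sqrt{2/q}\,\cos\pi(x_i-z)\quad\text{if }|x_i-z|<1/2,$$
and $a_i(z):=0$ otherwise. This is a unit vector, by the trigonometric sums above with $q$ in place of $T$.

**Definition 4** (Kernel). At a node $v$ with children $v'$ and $v''$, let
$$a:=a_{v'}\otimes a_{v''},\qquad b(z):=f\bigl(M(z)a(z)\bigr),\qquad c(z):=\chi\bigl(M(z)a(z)\bigr),\qquad a_v:=\frac{b}{\max(|b|,1/2)}.$$
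Define the *load* of $v$ by
$$N:=\sum_zc(z)+L\sum_{\{z,z'\}:\ z\ne z',\ \varphi(z)=\varphi(z')}c(z)c(z'),$$
and the *health* of $v$ by
$$\theta_v:=\min\Bigl\{\operatorname{clip}\Bigl(\frac{|b|^2-1+2\eta}{\eta}\Bigr),\ \operatorname{clip}\Bigl(2-\frac{2N}L\Bigr)\Bigr\}.$$
Call $v$ *alive* if every internal node of its subtree, $v$ included, has positive health. Leaves are always alive. Let $\theta$ be the minimum of $\theta_v$ over all internal nodes.

Three facts follow by induction, for every fixed discrete seed. All these quantities are Lipschitz in $x$. They are unchanged when $x$ and $z$ are shifted by the same integer vector. And $a_v(z)\neq0$ forces $|x_i-z_i|<1/2$ for all $i\in S_v$.

**Lemma 5** (Alive lists are short and flat). *If $v$ is alive, then $a_v$ is a unit vector with at most $L$ nonzero entries, each at most $2^{-T/2}$. If $v$ is also internal, the centers in the support of $a_v$ have distinct fingerprints.*

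*Proof.* For a leaf, use $q\le L$ and $2/q=2^{-T}$. For an internal node, $|b|^2>1-2\eta\ge1/2$. So $a_v=b/|b|$ and $a_v(z)^2\le(4/T)2^{-T}\le2^{-T}$. Every center in the support has $c(z)=1$. Therefore $N<L$ both bounds their number and forbids a shared fingerprint. ∎

Recap: as long as the nodes stay alive, every list has length $n^{o(1)}$. The next section shows that they almost always do, and that the lists move no faster than they should.

## 3. Behavior of the Kernel

Fix $x,u\in\mathbb R^n$ and move along the line $x+tu$. A dot denotes $d/dt$. There are finitely many discrete seeds, and finitely many relevant centers on each bounded interval. So at almost every $t$, all derivatives below exist for all seeds at once. The chain rule holds almost everywhere with my convention at corners, because a Lipschitz function has derivative zero almost everywhere on each level set. Statements about derivatives are meant at such $t$.

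Let $I_v$ indicate that $v$ is alive, and let $J_v:=I_{v'}I_{v''}$. Let $E_v$ and $P_v$ denote expectation and probability conditioned on the seeds of all heights below that of $v$. Those seeds determine $J_v$, $a$, and $\dot a$.

### 3.1. Eigen Behavior

Put
$$\Lambda:=\frac{1+83/T^2}{1-2\eta},\qquad\text{so that}\qquad\Lambda^H=1+O\bigl((\log n)^{-1/3}\bigr).$$

**Lemma 6** (Eigenvalue of the kernel). *For a node $v$ of height $h$,*
$$E\bigl[I_v|\dot a_v|^2\bigr]\le\Lambda^h\pi^2\sum_{i\in S_v}u_i^2.$$

*Proof.* (Leaves.) Here $|\dot a_i|^2\le\pi^2u_i^2\cdot(2/q)\sum\sin^2\pi(x_i+tu_i-z)=\pi^2u_i^2$, where the sum is over $q$ consecutive centers.

(One kernel.) We have $\dot b(z)=f'(M(z)a(z))M(z)\dot a(z)$. Therefore
$$E_v|\dot b|^2=\sum_z\dot a(z)^2\sum_{k=1}^B2^{-k}\cdot2^kf'\bigl(2^{k/2}a(z)\bigr)^2\le\Bigl(1+\frac{83}{T^2}\Bigr)|\dot a|^2. \tag{3}$$
The equality is (2), and it needs no independence among the multipliers. The inequality is Lemma 3; centers with $a(z)=0$ contribute nothing. The same computation with $\chi$ gives
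$$E_v|\dot c|^2\le(L/8)\,|\dot a|^2. \tag{4}$$

(Normalize.) Being alive is an open condition on $t$. If $I_v=1$, then $a_v=b/|b|$ nearby, so $|\dot a_v|^2\le|\dot b|^2/|b|^2\le|\dot b|^2/(1-2\eta)$.

(Induct.) If $J_v=1$, both children are unit vectors nearby, so (1) applies. Since $I_v\le J_v$,
$$E\bigl[I_v|\dot a_v|^2\bigr]\le\Lambda\,E\bigl[J_v|\dot a|^2\bigr]\le\Lambda\,E\bigl[I_{v'}|\dot a_{v'}|^2\bigr]+\Lambda\,E\bigl[I_{v''}|\dot a_{v''}|^2\bigr].$$
The children have height at most $h-1$, and their coordinates partition $S_v$. ∎

### 3.2. Pruning Rarely Fails

**Lemma 7** (Health of one node). *At every point, if $J_v=1$ then $P_v\{\theta_v<1\}\le n^{-10}$.*

*Proof.* By Lemma 5, $a$ is a unit vector with at most $L^2$ nonzero entries, and $a(z)^2\le2^{-2T}$. We must bound the chance that $|b|^2<1-\eta$ or $N>L/2$. Let $h$ be the height of $v$.

(Fingerprints.) Two centers in the support of $a$ differ by less than $1$ in every coordinate, so they are distinct modulo $1$. Their fingerprints agree only if $\alpha_h$ is a root of a nonzero polynomial of degree at most $n$. Some pair collides with probability at most $L^4n2^{-B}\le n^{-18}$. Fix an $\alpha_h$ without collisions. Since $Q_h$ has $L^2$ uniform coefficients, the multipliers on the support are now independent.

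(Mass.) A nonzero term $f(2^{k/2}a(z))$ requires $2^{-2T}<2^ka(z)^2<2^{-T}$. This forces $k\ge1$. If $a(z)^2\ge2^{-B}$, it also forces $k\le B$, and then Lemma 3 gives $E\,b(z)^2=a(z)^2$. The other centers carry total mass at most $L^22^{-B}\le\eta/2$. Hence $1-\eta/2\le E|b|^2\le1$. The summands of $|b|^2$ lie in $[0,2^{-T}]$, so Chernoff's bound gives
$$P\{|b|^2<1-\eta\}\le\exp(-\eta^22^T/8)=n^{-\omega(1)}.$$

(Load.) Without collisions, $N$ is at most the number of $z$ with $M(z)^2a(z)^2>4^{-T-1}$. By (2), $P\{M(z)^2>s\}\le2/s$ for all $s>0$. So this number has mean at most $2\cdot4^{T+1}=L/8$. By Chernoff's bound it exceeds $L/2$ with probability at most $(e/4)^{L/2}=n^{-\omega(1)}$. ∎

A rare region could still have a large boundary. The next lemma rules that out.

**Lemma 8** (Health of the tree). *At every point, $P\{\theta<1\}\le n^{-9}$. Moreover, $E|\dot\theta|\le n^{-3}|u|$.*

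*Proof.* If $\theta<1$, a lowest node with $\theta_v<1$ has $J_v=1$. Lemma 7 and a union bound give the first claim.

Almost everywhere, $\dot\theta\ne0$ implies $0<\theta<1$ and $\dot\theta=\dot\theta_v$ for a node that attains the minimum. All nodes are then alive. Thus
$$|\dot\theta|\le\sum_vJ_v\,\mathbf 1\{\theta_v<1\}\,|\dot\theta_v|. \tag{5}$$
Suppose $J_v=1$. The first clip in $\theta_v$ moves only when $|b|<1$, and then at speed at most $2|\dot b|/\eta$. At most $L^2$ entries of $c$ or $\dot c$ are nonzero, so $|\dot N|\le(1+L^3)\|\dot c\|_1\le2L^4|\dot c|$. Together,
$$|\dot\theta_v|\le2T^2|\dot b|+4L^3|\dot c|.$$
By (3), (4), (1), and Lemma 6, we get $E[J_v\dot\theta_v^2]=O(L^7)|u|^2$. Now apply Cauchy–Schwarz and Lemma 7 to each term of (5). The result is $E|\dot\theta|\le n\cdot n^{-5}\cdot O(L^{7/2})|u|\le n^{-3}|u|$. ∎

Recap: the root holds at most $L$ centers, and their weights move at root-mean-square speed at most $(\pi+o(1))|u|$. The full product of the $n$ leaves, with its $q^n$ centers, moves at speed $\pi|u|$. It remains to pick one center.

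## 4. From Lists to Rounding

### 4.1. A Race of Clocks

Let $C_1,C_2,\dots$ be independent exponential variables of mean $1$. The *winner* for a finite probability vector $p$ is the $j$ with $p_j>0$ that minimizes $C_j/p_j$. It equals $j$ with probability $p_j$. The formula $1/m_j$ in the next proof is known [MJ18, AS19].

**Lemma 9** (Two races). *The winners for $p$ and $p'$ differ with probability at most*
$$\Delta(p,p'):=\sum_{j<k}|p_jp'_k-p_kp'_j|.$$

*Proof.* Suppose $p_j,p'_j>0$. Then $j$ wins both races when $C_k>C_j\max(p_k/p_j,\,p'_k/p'_j)$ for all $k\neq j$. This has probability $1/m_j$, where $m_j:=\sum_k\max(p_k/p_j,\,p'_k/p'_j)$. So $j$ wins only the first race with probability
$$p_j-\frac1{m_j}=\frac{p_j}{m_j}\sum_k\Bigl(\frac{p'_k}{p'_j}-\frac{p_k}{p_j}\Bigr)^+\le\sum_k(p_jp'_k-p_kp'_j)^+.$$
The equality uses $\sum_kp_k/p_j=1/p_j$. The inequality uses $m_j\ge1/p'_j$. The last bound also holds when $p_j=0$ or $p'_j=0$. Sum over $j$. ∎

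The clocks must come from a short seed. Let $K:=2LB$. The *continuous seed* consists of independent uniform numbers $\tau,\xi,\omega_1,\dots,\omega_K\in[0,1)$. For $\varphi\in\mathbb F$, let $\beta(\varphi)\in\{0,1\}^K$ list the bits of $(1,\varphi,\dots,\varphi^{2L-1})$. Put
$$C_\varphi:=-\ln\bigl(1-\operatorname{frac}\langle\beta(\varphi),\omega\rangle\bigr).$$

Any $2L$ of these clocks are independent exponential variables. Indeed, by Vandermonde's determinant, any $2L$ of the vectors $\beta(\varphi)$ are linearly independent over $\mathbb F_2$, hence over $\mathbb Q$. So every nontrivial Fourier coefficient of the joint law of their fractional parts vanishes.

### 4.2. Actual Construction

Let $A$ be the vector at the root, and let $p(z):=A(z)^2$.

**Definition 10** (Rounding). If $\tau<\theta(x)$, let $z$ minimize $C_{\varphi(z)}/p(z)$ over the support of $A$, breaking ties lexicographically. Set $R(x):=\lfloor z+\frac12\mathbf 1\rfloor$. Otherwise *fall back* to $R(x):=\lfloor x+\xi\mathbf 1\rfloor$.

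With derivatives taken in direction $u$, and the sum taken over unordered pairs of distinct centers, let
$$D_u:=\sum_{\{z,z'\}}\bigl|p(z)\dot p(z')-p(z')\dot p(z)\bigr|.$$

**Proposition 11** (From speed to separation). *For all $x,u\in\mathbb R^n$,*
$$P\{R(x)\ne R(x+u)\}\le\int_0^1E[\theta D_u](x+tu)\,dt+n^{-2}|u|.$$

*Proof.* Fix the discrete seed. Cut $[0,1]$ into steps of length $\epsilon$. Let $y$ and $y'$ be the points at the two ends of one step. Integrals in the three cases below are over this step, and constants in $O(\cdot)$ may depend on everything but $\epsilon$ and the step. There are three ways to have $R(y)\ne R(y')$.

(Exactly one falls back.) This has probability $|\theta(y)-\theta(y')|\le\int|\dot\theta|$.

(Both fall back.) The shifted cubes must then differ. The probability is at most $(1-\theta(y))\,\epsilon\|u\|_1$.

(Neither falls back.) This has probability at most $\theta(y)$ and is independent of the clocks. The root is then alive at both points. By Lemma 5, each race can be viewed as a race among fingerprints, and at most $2L$ fingerprints take part in total. Identifying centers that share a fingerprint does not increase $\Delta$, by the triangle inequality. So by Lemma 9, the winning fingerprints differ with probability at most $\Delta(p(y),p(y'))$.

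Suppose the winning fingerprints agree and the winning centers do not. By Lemma 5, the winner at $y$ then lies outside the support at $y'$. That has probability at most $|A(y)-A(y')|^2=O(\epsilon^2)$.

Substitute $p(y')=p(y)+\int\dot p$ into $\Delta$. Since $p$ and $\theta$ are Lipschitz,
$$\theta(y)\,\Delta(p(y),p(y'))\le\int\theta D_u+O(\epsilon^2).$$

(Sum up.) Add over all steps and let $\epsilon\to0$. Given the discrete seed, the separation probability is at most
$$\int_0^1\bigl(\theta D_u+|\dot\theta|+(1-\theta)\|u\|_1\bigr)\,dt.$$
Average over the discrete seed. By Lemma 8, the last two terms contribute at most $(n^{-3}+n^{-9}\sqrt n)|u|\le n^{-2}|u|$. ∎

*Proof of Theorem 1.* (Shape.) The winning center has $\|z-x\|_\infty<1/2$. So $\|R(x)-x\|_\infty<1$ in both branches. Fingerprints ignore integer shifts, so $R(x+k)=R(x)+k$.

(Cost.) The seed has $s(n):=H(L^2+1)B+K+2=n^{o(1)}$ entries, a bit being read from a uniform number by comparing it with $1/2$. Evaluate the tree from the leaves upward, and fall back as soon as some $\theta_v$ is $0$. Every node evaluated has alive children. By Lemma 5 it costs $O(L^2|S_v|+L^4)$ operations once the powers of $\alpha_h$ are tabulated. The race costs $O(LK)$. The total is $n^{1+o(1)}$.

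(Separation.) When $\theta>0$, the vector $A$ has norm $1$, and
$$D_u=2\sum_{\{z,z'\}}A(z)A(z')\,\bigl|A(z)\dot A(z')-A(z')\dot A(z)\bigr|\le2\cdot\frac1{\sqrt2}\cdot|\dot A|. \tag{6}$$
The inequality is Cauchy–Schwarz. One factor is bounded using $\sum_{\{z,z'\}}p(z)p(z')\le1/2$. The other is bounded using Lagrange's identity, by which the squared differences sum to $|A|^2|\dot A|^2-\langle A,\dot A\rangle^2$. Lemma 6 now gives $E[\theta D_u]\le\sqrt2\pi\Lambda^{H/2}|u|$. Apply Proposition 11. ∎

## 5. From Rounding to an Explicit Tile

The seed is far shorter than $\sqrt n$. So we can afford to spend a few coordinates of the point itself on choosing the kernels for the other coordinates.

### 5.1. The Tile

Given a large $d$, let $n:=d-s(d)$. The function $s$ is nondecreasing, so $d-n\ge s(n)$. Write a point of $\mathbb R^d$ as $(x,y)$ with $x\in\mathbb R^n$. Let $R_y$ be the rounding whose seed is read from the fractional parts of the first $s(n)$ coordinates of $y$. Define
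$$\hat R(x,y):=(R_y(x),\lfloor y\rfloor),\qquad\Omega:=\hat R^{-1}(0).$$
The map $\hat R$ is deterministic, commutes with integer shifts, and costs $d^{1+o(1)}$ operations. Hence the integer translates of $\Omega\subseteq(-1,1)^d$ partition $\mathbb R^d$, and $\hat R$ locates points. Only the area is left to bound.

### 5.2. Its Surface Area

I use a standard form of Cauchy's formula [Gal11]. For every bounded measurable $\Omega\subseteq\mathbb R^d$, the limit
$$V(u):=\lim_{\epsilon\downarrow0}\epsilon^{-1}\operatorname{vol}\bigl(\Omega\,\triangle\,(\Omega-\epsilon u)\bigr)$$
exists in $[0,\infty]$. For a standard Gaussian vector $g\in\mathbb R^d$,
$$\operatorname{area}(\Omega)=\sqrt{\pi/2}\;E\,V(g). \tag{7}$$
The reference averages over the unit sphere, and (7) is the same formula by homogeneity. The triangle inequality makes $V$ subadditive.

*Proof of Theorem 2.* Let $X$ be uniform on $[0,1)^d$. Both this cube and $\Omega$ are fundamental domains for $\mathbb Z^d$. Therefore
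$$\operatorname{vol}\bigl(\Omega\,\triangle\,(\Omega-\epsilon u)\bigr)=2P\{\hat R(X)\ne\hat R(X+\epsilon u)\}.$$

(The first $n$ directions.) Let $u\in\mathbb R^n\times\{0\}$. The $y$-part of $X$ is a uniform seed, independent of the $x$-part. Proposition 11 and periodicity give
$$V(u)\le2E[\theta D_u]+2n^{-2}|u|,$$
where $E$ now also averages over $x\in[0,1)^n$. By Rademacher's theorem, for almost every $x$,
$$D_u=\sum_{\{z,z'\}}|\langle u,G_{zz'}\rangle|,\qquad G_{zz'}:=p(z)\nabla p(z')-p(z')\nabla p(z).$$
Let $g'$ be the projection of $g$ to the first $n$ coordinates. Then
$$\begin{aligned}\sqrt{\pi/2}\;E\,V(g')&\le2E\Bigl[\theta\sum_{\{z,z'\}}|G_{zz'}|\Bigr]+o(1)\\&\le2\sqrt2\,E\Bigl[\theta\Bigl(\sum_{i\le n}|\partial_iA|^2\Bigr)^{1/2}\Bigr]+o(1)\le2\sqrt2\pi\Lambda^{H/2}\sqrt n+o(1).\end{aligned}$$
The first inequality uses $E|\langle g',G\rangle|=\sqrt{2/\pi}\,|G|$. The second repeats (6), with Lagrange's identity applied to each coordinate. The third is Cauchy–Schwarz followed by Lemma 6 for $u=e_1,\dots,e_n$.

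(The seed directions.) For $i>n$, the value $V(e_i)$ is at most twice the average number of jumps of $\hat R$ per unit length along lines parallel to $e_i$. There are three cases.

- The coordinate supplies a bit, supplies $\tau$, or is unused. There are at most two jumps.
- The coordinate supplies $\xi$. There is one jump, plus at most $n$ more if $R_y(x)$ falls back. By Lemma 8 the average is at most $1+n^{-8}$.
- The coordinate supplies some $\omega_j$. Then $p$ and $\theta$ are constant along the line. Take two centers in the race. The period splits into at most three intervals on which each of their clocks is constant or has the form $-\ln(\text{const}-\omega_j)$. On each interval, the derivative of $p(z')C_{\varphi(z)}-p(z)C_{\varphi(z')}$ vanishes identically or at most once. So the order of the two centers changes $O(1)$ times, and there are $O(L^2)$ jumps in all.

(Sum up.) By subadditivity, $V(g)\le V(g')+\sum_{i>n}|g_i|V(e_i)$. So (7) gives
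$$\operatorname{area}(\Omega)\le2\sqrt2\pi\Lambda^{H/2}\sqrt n+O\bigl(s(d)L^2\bigr)=(2\sqrt2\pi+o(1))\sqrt d.\qquad∎$$

### 5.3. A Note on Precision

The theorems count operations on real numbers, but little precision is involved. On lists of length at most $L$, a kernel is $n^{O(1)}$-Lipschitz. The tree therefore amplifies numerical errors by at most $n^{O(H)}$. The only discontinuous steps are those that use $\tau$, $\xi$, and the clocks. With probability $1-\delta$, all of them have margin $(\delta/n)^{O(1)}$. So $O(\log^2n+\log(1/\delta))$ bits after the binary point reproduce $R(x)$ with probability $1-\delta$. For the tile, they reproduce $\hat R$ outside a $\delta$ fraction of space.

## 6. Consequences

Let $\kappa\ge1$ be an absolute constant with $P\{R(x)\ne R(y)\}\le\kappa|x-y|$ in every dimension.

### 6.1. Replicable Mean Estimation

An algorithm is *$\rho$-replicable* [ILPS22] if two runs with the same internal randomness and independent samples return identical outputs with probability at least $1-\rho$.

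**Corollary 12** (Fast replicable means). *Let $\rho,\delta\in(0,1)$ and $\varepsilon>0$. For distributions on $\mathbb R^n$ whose coordinates have variance at most $1$, there is a $\rho$-replicable estimator of the mean whose $\ell_\infty$ error is at most $\varepsilon$ with probability $1-\delta$. It uses*
$$m=O\Bigl(\frac{n}{\rho^2\varepsilon^2}+\frac{\log(1/\delta)}{\varepsilon^2}\Bigr)$$
*samples and $O(mn)+n^{1+o(1)}$ operations. For Euclidean error $\varepsilon$, multiply $m$ by $n$.*

*Proof.* Let $\mu$ be the mean. Let $\hat\mu$ be the average of $m_0\ge128\kappa^2n/(\rho\varepsilon)^2$ samples, and let $w:=(\varepsilon/4)R(4\hat\mu/\varepsilon)$. Two independent averages are at expected distance at most $\sqrt{2n/m_0}$. So two runs obtain different $w$ with probability at most $\rho/2$. By Chebyshev's inequality, $|\hat\mu-\mu|\le\varepsilon/4$ except with probability $\rho/8$.

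Put $\delta':=\min(\delta,\rho/8)$. Let $\tilde\mu$ be the coordinatewise median of means of $O(\varepsilon^{-2}\log(n/\delta'))$ samples. Then $\|\tilde\mu-\mu\|_\infty\le\varepsilon/4$ except with probability $\delta'$.

Output $w$ if $\|w-\tilde\mu\|_\infty\le3\varepsilon/4$, and output $\tilde\mu$ otherwise. The error is at most $\varepsilon$ whenever $\tilde\mu$ is accurate. Each run outputs its $w$ except with probability $\rho/4$, which gives replicability. For Euclidean error, replace $\varepsilon$ by $\varepsilon/\sqrt n$. ∎

For constant $\delta$, these sample sizes match the lower bounds of [HIKLY24] for algorithms with a fixed sample size, up to logarithmic factors. The polynomial-time algorithms of that paper in the same model take about $n$ times as many samples.

### 6.2. Partitions of Normed Spaces

**Corollary 13** (Fast separating partitions). *For $1\le p\le\infty$ and $\lambda>0$, there is a random partition of $\mathbb R^n$ into cells of $\ell_p$-diameter at most $\lambda$ that separates $x$ and $y$ with probability $O(n^{\max(1/2,1/p)})\|x-y\|_p/\lambda$. The cell of a point is found in $n^{1+o(1)}$ operations.*

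*Proof.* The cells $R^{-1}(k)$ have $\ell_p$-diameter at most $2n^{1/p}$. Rescale, and use $|u|\le n^{\max(0,\,1/2-1/p)}\|u\|_p$. ∎

This order is optimal for every $p$, even with unlimited time [CCGGP98, Nao24].

### 6.3. Summary

| Tile | Surface area | Point location | Explicit |
|---|---|---|---|
| Cube | $2n$ | $O(n)$ | yes |
| Product of [KORW08] tiles of dimension $\log n$ | $O(n/\sqrt{\log n})$ | polynomial | no |
| [KORW08] | $4\pi\sqrt n$ | exponential | no |
| Theorem 2 | $(2\sqrt2\pi+o(1))\sqrt n$ | $n^{1+o(1)}$ | yes |

The order of the area and the exponent of the time are now both optimal. I do not determine the best constant, which lies between $\sqrt{2\pi e}\approx4.13$ and $2\sqrt2\pi\approx8.89$. Nor does this construction decide whether a convex tile can have area $O(\sqrt n)$.
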